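\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\sph}{\hat{\mathbb{C}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tg}{\tilde g}

\title{Conformal matings of typical infinite trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For almost every parameter $c$ with respect to harmonic measure on the connectedness locus, the Julia set of $z^d+c$ is an infinite tree in which the critical orbit is dense. We show that in every degree $d\ge3$, almost every pair of these trees can be glued along harmonic measure to form the Julia set of a rational map, unless their dividing fixed points are ray equivalent. This extends the mating theorem of Rees, Shishikura and Tan from a countable set of pairs to a set of full measure. The main new ingredient is an estimate for the number of long lifts of a wandering arc.
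\end{abstract}

\section{Introduction}

Suppose the Julia set $\J$ of a monic polynomial of degree $d$ is a {\em dendrite}, that is, a locally connected continuum without loops. The landing points of the external rays define a continuous map $\eta$ from $\TT=\mathbb R/\mathbb Z$ onto $\J$, which takes Lebesgue measure to harmonic measure. Given two such polynomials, glue $\eta_1(t)$ to $\eta_2(-t)$ for every $t$. The polynomials descend to a map $f$ of the quotient space $X$, called the {\em topological mating}. Points with the same image in $X$ are {\em ray equivalent}. The polynomials are {\em conformally mateable} if
\begin{enumerate}[leftmargin=1.75cm,label={\rm (CM\arabic*)}]
\item $X$ is a sphere.
\item $f$ is topologically conjugate to a rational map.
\end{enumerate}
In this case, the two trees acquire a common shape on the Riemann sphere, in which their harmonic measures coincide.

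Ivrii, Lin, Rohde and Sygal \cite{ILRS} ask whether infinite trees have natural conformal shapes. They find that the shape of the infinite trivalent tree is described by a mating. For a single random tree, conformal realizations were constructed by Lin and Rohde \cite{LR}, and by Huang \cite{Huang} in the dynamical setting. There, the exterior of the tree is a disk with a known conformal structure. When two dendrites are glued to each other, no such disk remains, and the whole conformal structure has to be recovered from the combinatorics.

We solve this problem for typical polynomials $z^d+c$ with $d\ge3$. Choose $c$ according to harmonic measure on the boundary of the connectedness locus. Almost surely, the polynomial is Collet--Eckmann, its Julia set is a dendrite, and the ray with the angle of $c$ lands at the critical value \cite{GSw,Smirnov,GSm}. Exactly one fixed point is not the landing point of a fixed ray. We call it the {\em dividing fixed point}.

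\begin{theorem}\label{main}
Let $d\ge3$. For almost every pair $(c_1,c_2)$ with respect to the product of harmonic measures, the polynomials $z^d+c_1$ and $z^d+c_2$ are conformally mateable if and only if their dividing fixed points are not ray equivalent.
\end{theorem}

Periodic rays which land together have the same period, so the condition involves only finitely many rays. For instance, it holds whenever different numbers of rays land at the two fixed points.

\begin{remark}
We do not settle the quadratic case. The assumption $d\ge3$ is essential in Theorem \ref{thick}, whose analogue for $d=2$ fails because of the straight lines on the pillowcase of a Latt\`es map. It is also used, for convenience, in Lemma \ref{typical}.
\end{remark}

\subsection{The mating problem}

Matings were introduced by Douady and Hubbard, see \cite{PM,Questions} for surveys and open questions. The fundamental result concerns polynomials with finite critical orbits \cite{Rees,Shishikura,Tan}:

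\begin{theorem}[Rees, Shishikura, Tan]\label{RST}
Two polynomials $z^d+c_1$, $z^d+c_2$ with strictly preperiodic critical points are conformally mateable if their dividing fixed points are not ray equivalent.
\end{theorem}

Its proof rests on Thurston's theorem \cite{DH}, which needs a finite postcritical set. Conformal matings have since been constructed for geometrically finite polynomials \cite{HT}, for Siegel polynomials of bounded type \cite{YZ}, and for the basilica with a non-renormalizable polynomial \cite{AY}. In each of these cases, the postcritical set is small or there is a Fatou component. In Theorem \ref{main}, the Fatou set is empty and both critical orbits are dense in the sphere. A probabilistic counterpart is the mating of two Brownian trees \cite{DMS}.

\subsection{Strategy of proof}

Cut the two dynamical planes along equipotentials of height $d^{-k}$ and glue the inner parts together. This gives Riemann spheres $S_k$. We study the modulus $M_k$ of the curves in $S_k$ whose projections to $X$ have a definite diameter.

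\medskip
{\em Step 1.} For a typical pair, $X$ is a sphere and $f$ is expanding (Section \ref{sec:typical}).

\medskip
{\em Step 2.} An arc of length $L$ which is disjoint from its forward images has at most $e^{o(n)}L$ macroscopic lifts under $f^n$ (Sections \ref{sec:words}--\ref{sec:arcs}). Where the arc does not spiral, this comes from an Euler characteristic count, in the spirit of the pole count in \cite{DH} and of McMullen's amenability criterion \cite{McM}. Where it spirals, we use a finite version of the Levy cycle argument of \cite{Tan}. Wandering continua of postcritically finite maps were studied in \cite{CG}.

\medskip
{\em Step 3.} If the $M_k$ are unbounded, there are such arcs with $L\ge e^{cn}$ which have $e^{-o(n)}L^2$ macroscopic lifts (Section \ref{sec:modulus}). Hence the $M_k$ are bounded, and this produces the rational map (Section \ref{sec:convergence}).

\medskip
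The use of bounded modulus as a criterion for uniformization comes from Bonk--Kleiner and Bourdon--Kleiner, see \cite{BK}. Record scales and a limiting scalar function, as in Step 3, appear in the recent proof of Cannon's conjecture \cite{OAI}. There the contradiction comes from the group action, which is not available here.

\section{Typical pairs}\label{sec:typical}

This section constructs the topological mating and describes its expansion. Constants $c,C>0$ may depend on the two polynomials and change from line to line.

\subsection{The formal mating}

Let $\sigma(t)=dt$. We label the rays of the second polynomial by the negatives of their angles, and write $\alpha,\beta$ for the angles of the two critical values. They are independent and uniformly distributed. The angles $\sigma^i\alpha$ and $\sigma^i\beta$ are the {\em postcritical angles of index $i$}.

Let $G_1,G_2$ be the Green's functions. Glue $\{G_1\le1\}$ to $\{G_2\le1\}$ along their boundaries to form a sphere $S$. The common boundary is the {\em equator}, which we identify with $\TT$. A {\em ray} is now a closed arc from $\J_1$ to $\J_2$. Define $g:S\to S$ by the two polynomials near the Julia sets, and by $(t,G)\mapsto(\sigma t,\chi(G))$ in between. Here $\chi$ is a diffeomorphism of $[0,1]$ equal to $d\cdot G$ near $0$ and to $G$ near $1$. The map $g$ is a smooth quasiregular cyclic covering with two critical points. Write $S_k$ for $S$ with the complex structure pulled back by $g^k$. Then $g:S_{k+1}\to S_k$ is holomorphic, while the identity $S_{k+1}\to S_k$ is quasiconformal with dilatation independent of $k$. Let $\pi:S\to X$ be the map which collapses the ray classes, and let $\zeta=\pi|_\TT$.

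The $d$ angles $\sigma^{-1}(\alpha)$ cut $\TT$ into sectors. The {\em $\alpha$-itinerary} of an angle is the sequence of sectors visited by its orbit. Recall that for a dendrite Julia set and non-periodic $\alpha$, two rays whose landing points are not precritical land together if and only if they have the same itinerary (see \cite[Section 2]{Huang}). A {\em leaf} is a pair of distinct angles whose rays land together in $\J_1$ or in $\J_2$. Its {\em length} is the distance between them.

\begin{lemma}\label{typical}
Almost surely, the following hold for some $\kappa\in(0,1)$ and $i_0\ge1$.
\begin{enumerate}[leftmargin=1.5cm,label={\rm (T\arabic*)}]
\item The $2N$ postcritical angles of index $<N$ are $cN^{-4}$-separated.
\item A leaf with an endpoint within $\delta$ of one of these angles has length at most $CN^C\delta^\kappa$.
\item For $x\in\{\alpha,\beta\}$ and all large $N$, there is an $n\in[N,2N]$ such that $\dist(\sigma^{n-i}x,\{\alpha,\beta\})\ge e^{-\sqrt i}$ for $i_0\le i<n$.
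\end{enumerate}
\end{lemma}

\begin{proof}
The difference of two postcritical angles is uniformly distributed, so (T1) follows from the Borel--Cantelli lemma. By (T1), the inequality in (T3) is automatic for $i\ge\log^3N$. Condition on the first $\log^4N$ digits of $\alpha$ and $\beta$. If $i_0$ is large, the remaining inequalities are implied by an event of probability at least $1/2$ which depends only on the digits of $x$ within $\log^4N$ places of the $n$-th. There are $cN/\log^4N$ independent such events, which gives (T3).

We prove (T2) for $\J_1$. Draw the convex polygon with vertices $\sigma^{-1}(\alpha)$ and its pullbacks into the sectors. The first $n$ generations of polygons cut the circle into {\em cylinders}, on which the first $n$ symbols of the itinerary are constant. A cylinder consists of at most $n$ arcs of total length $d^{-n}$. A chord meets at most two sectors, and the polygons that it crosses inside one sector map to polygons crossed by a single chord. By induction, a chord crosses fewer than $2^n$ polygons. Applying this to the chords between the points of an $\eps/2$-net, we see that at most $C\eps^{-2}2^n$ cylinders have diameter $\ge\eps$.

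Call two distinct angles a {\em pair} if they lie in the closure of a common cylinder for every $n$. Condition on the first $2n$ digits of $\alpha$. This confines $\alpha$ to an interval which contains at most $n$ angles of period $\le n$. Between these angles, the polygons move continuously and by less than $d^{-2n}$. A postcritical angle $x$ of index $i\ge2n$ is still uniformly distributed. Hence, the probability that a pair of length $\ge\eps=e^{-cn}$ has an endpoint within $d^{-n}$ of $x$ is at most $Cn^2\eps^{-2}(2/d)^n$. For small $c$, almost surely, this happens for no large $n$ and no $i\in[2n,e^{cn}]$.

Since a pair lies in a closed sector, $\sigma$ does one of two things. Either it stretches the short arc of the pair by the factor $d$ onto the short arc of the image, or the short arc of the image contains $\alpha$. We call the second event a {\em birth}. Suppose a pair has an endpoint within $d^{-n}$ of an angle of index $i<2n$. After $j=\lceil2n/3\rceil$ iterates, its length is at most $e^{-c(n-j)}$ by the previous paragraph. If there were a birth during these iterates, the last one would contradict (T1). So the original pair is even shorter. This proves (T2) for pairs, the case $i>e^{cn}$ being trivial.

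A leaf which does not land at a precritical point is a pair. Taking $\delta=0$, we see that $\alpha$ is the only ray at the critical value. The rays at a precritical point are therefore the vertices of a polygon. Adjacent vertices form a pair, so (T2) holds for all leaves.
\end{proof}

\subsection{The topological mating is a sphere}

If a ray class contains a cycle or has infinite diameter as a graph, then $X$ is not a sphere \cite[Proposition 4.12]{PM}. A class containing both dividing fixed points has a cycle, since otherwise $g$ would fix the rays of the path between them. This proves the ``only if'' part of Theorem \ref{main}. From now on, we assume (T1)--(T3) and that the dividing fixed points are not ray equivalent.

\begin{lemma}\label{classes}
The ray classes are finite trees of uniformly bounded diameter.
\end{lemma}

\begin{proof}
By (T2), the class of a postcritical angle is a single ray, and the class of a precritical point is a star of $d$ rays. Only finitely many rays land at any point \cite{Kiwi}. It remains to bound the length $L\ge2$ of a sequence $t_0,\dots,t_L$ in which consecutive angles form leaves of $\J_1$ and $\J_2$ alternately. Such a sequence is not precritical, so its iterates have the same form.

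Choose a time $j_0$ by which each of its leaves has undergone a birth. Suppose that at a time $j>j_0$ a leaf, say of $\J_1$, is born with length $\delta<\delta_0$. By (T2), a neighbouring leaf has length at most $C\delta^\kappa$. If the neighbour was last born at time $j-i$ with length $\delta'$, its short arc contains $\sigma^i\beta$. If the constant $\delta_0$ is small, (T1) gives $i\ge\delta^{-c}$, so that $\delta'\le d^{-i}\le\delta/2$. Repeating this, we arrive at one of the finitely many births before time $j_0$. Its length bounds both the number and the duration of the steps, so $j$ is bounded. After replacing the sequence by an iterate, we may therefore assume that its leaves have length $\ge\delta_0$ at all times. By (T2), the orbits of its angles stay at a distance $\delta_1>0$ from $\alpha$ and $\beta$, independent of $L$.

Pick strictly preperiodic angles $\alpha',\beta'$ within $\delta_1/2$ of $\alpha,\beta$. We take them so close that the periodic rays in the classes of the dividing fixed points have the same landing pattern. The corresponding polynomials are mateable by Theorem \ref{RST}. The itineraries of the $t_i$ do not change, so our sequence consists of leaves of these polynomials as well. If $L$ could be arbitrarily large, a limit would give an infinite sequence of this kind, contrary to \cite[Proposition 4.12]{PM}.
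\end{proof}

It follows that ray equivalence is a closed relation. By Moore's theorem, $X$ is a sphere, $\pi$ is a uniform limit of homeomorphisms, and $f$ is a branched covering with two critical values \cite{PM}. We fix a round metric on $X$. We write $P_N\subset X$ for the set of postcritical points of index $<N$.

\subsection{Expansion}

Given a finite cover of $X$ by small open Jordan domains $U$, a {\em patch of level $n$} is a component of some $f^{-n}(U)$. We choose $r>0$ so that every ball of radius $3r$ lies in one of the domains $U$.

\begin{lemma}\label{expansion}
The cover can be chosen so that the following hold.
\begin{enumerate}[leftmargin=1.5cm,label={\rm (E\arabic*)}]
\item Patches are disks, and their diameters tend to $0$ as the level tends to $\infty$.
\item A chain of $R\ge2$ patches of level at least $n+C\log R$ lies in a patch of level $n$.
\item A patch $V$ of level $n\ge2$ lies in a full continuum $F$ such that any two points of $\pi^{-1}(V)$ are joined in $\pi^{-1}(F)$ by at most $C\log n$ pieces of rays and of the equator. If $N$ is large, $n\ge C\log^2N$, and $F$ contains a point of $P_N$, then $\zeta^{-1}(F)$ lies within $N^{-5}$ of the angle of this point.
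\item There is a $D$ such that for every $x\in X$ and infinitely many $n$, some $U\supset B(f^n(x),2r)$ pulls back to a patch around $x$ with degree at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em $\delta$-flower} is a set $\zeta(E)$, where $E$ is a finite union of arcs of length $\le\delta$, each containing an angle of one fixed ray class. Every point of $X$ is interior to such a set. Let $F_0$ be a small flower with its small complementary components filled in, and let $F_{n+1}$ be a component of $f^{-1}(F_n)$. As long as these sets are small, the degree $D_n$ of $F_n\to F_0$ increases only after the {\em critical times}, when $F_n$ contains a critical value. Moreover, $F_n$ is the filling of a connected union of $D_n$ flowers of size $\delta d^{-n}$, and $\zeta^{-1}(F_n)$ has measure at most $D_nd^{-n}$.

Suppose $F_n$ contains $\zeta(x)$, where $x$ has index $<N$. By the bound on the measure, one of the flowers meets $\zeta(B(x,D_nd^{-n}))$. We pass from flower to flower, applying (T2) to each of the at most $CD_n$ leaves on the way. This shows that all angles of the flowers lie in
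\begin{equation}\label{eq:trace}
B\bigl(x,\ CN^C(D_nd^{-n})^{\kappa^{CD_n}}\bigr).
\end{equation}
If this arc is short, the image of its complement is a large continuum disjoint from the flowers. So the arc contains all of $\zeta^{-1}(F_n)$.

Write $F(\delta)$ for the filling of $\zeta(B(\alpha,\delta))$ or of $\zeta(B(\beta,\delta))$. For the same reason, its angles lie within $C\delta^c$ of the centre. By (T1), for small $\delta$, the first critical time $n\ge1$ in a sequence of pullbacks of $F(\delta)$ satisfies $n\ge\delta^{-c}$. Up to this time the degree is $d$. By \eqref{eq:trace}, the $n$-th pullback lies in a set $F(\delta')$ with $\delta'=Cd^{-cn}\le\delta/2$.

Return to a general sequence $F_n$. It is univalent until its first critical time $n_1$, when it lies in some $F(\delta_1)$ with $\delta_1$ small and $\delta_1\le Cd^{-cn_1}$. We now follow the pullbacks of $F(\delta_1)$, restart with $F(\delta_2)$ at the next critical time $n_2$, and so on. Between restarts, $F_n$ lies in the filling of $d$ flowers of size $2\delta_jd^{-(n-n_j)}$. Hence all $F_n$ are small and $\diam F_n\to0$ uniformly. Each gap $n_{j+1}-n_j$ is exponential in the previous one, so $D_n\le d^{\log^*n+C}$, where $\log^*$ is the iterated logarithm. For large $n$, the radius in \eqref{eq:trace} is then at most $CN^C\exp(-n^{2/3})$.

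Choose each $U$ inside a small flower. This gives (E1) and (E3). By (E1), there is an $n_0$ such that two intersecting patches of level $\ge n_0$ lie in a patch of level $0$. Lifting and iterating gives (E2).

If $n$ is as in (T3) and $F_n\ni\zeta(x)$, then $F_i\ni\zeta(\sigma^{n-i}x)$, so no large $i<n$ is a critical time. Thus, for such $n$, the patches of level $n$ around the critical value $\zeta(x)$ have bounded degree. To prove (E4) at a point $x\in X$, let $e(j)$ be the highest level of a patch containing $f^j(x)$ and a critical value. It is infinite for at most one $j$. A patch of level $n$ around $x$ can hit a critical value at time $j$ only if $e(j)\ge n-j$. So (E4) is clear if $\limsup e(j)$ is less than a large constant.

Otherwise, for a suitable $j_0$, there are arbitrarily large $j$ such that $e=e(j)$ is large and $e(j')\le e$ for $j_0\le j'<j$. Use (T3) to choose $n'\in[e/5,e/2]$ for the critical value in question. Put $n=j+n'$ and take any $U\supset B(f^n(x),2r)$. Its pullback to $f^j(x)$ contains that critical value, and so has bounded degree. If the further pullback hit a critical value at a time $j'\in[j_0,j)$, then $j-j'\le e$, and a patch of level $n'$ would contain two points of $P_{e+1}$. This contradicts (E3). For large $j$, there is at most one hit before time $j_0$.
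\end{proof}

\section{Background on words}\label{sec:words}

In this section, we encode paths by their crossings with the equator, and we compare disjointness of paths with disjointness of their straightened forms.

\subsection{Words and their sizes}

A {\em marked set} is a set $Z=f^{-a}(P_N)$ with $a\ge0$ and $N$ large compared to $a$. In the surface $\Sigma_Z=S\setminus\pi^{-1}(Z)$, the equator breaks into at most $d|Z|$ arcs, the {\em walls}, which cut $\Sigma_Z$ into disks. The dual graph of the walls in the universal cover is a planar tree. A path in $\Sigma_Z$ which is transverse to the walls gives a path in this tree, its {\em word relative to $Z$}. The letters are the oriented walls. A word is {\em reduced} if it does not backtrack. When reducing a word, we fix an order of cancellations and call the remaining letters {\em survivors}. For a closed curve $\gamma$, let $|\gamma|_Z$ be the length of its cyclically reduced word.

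Suppose that $Z$ contains $f^i(Z')$ and $P_i$. A path in $\Sigma_Z$ has $d^i$ lifts under $g^i$, which we regard as paths in $\Sigma_{Z'}$. We say that they have {\em depth} $i$. Since $g^{-1}(\TT)=\TT$, words lift letter by letter. For $i=0$, this operation just forgets some marked points.

A {\em peripheral line} in the tree is the axis of a loop around one marked class. A {\em fan} is a peripheral line or the set of edges at a vertex. The {\em size} of a set of edges is the least number of fans that cover it. For a path $b$, we write $T(b)$ for the size of the set of all edges that it crosses, and $\|b\|$ for the size of its reduced word. Lifting and forgetting take fans into fans, so they increase neither quantity.

\begin{lemma}\label{dictionary}
{\em (a)} If $\pi(b)$ lies in a patch of level $h\ge C\log^2N$, then $T(b)\le N^{C\log h}$ relative to $P_N$.

{\em (b)} If $\|b\|\le R$, where $R\ge2$, then $b$ is homotopic in $\Sigma_Z$ to a path each of whose lifts of depth $i$ projects into a patch of level at least $i-C\log R$, provided this number is positive.
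\end{lemma}

\begin{proof}
(a) Let $F$ be as in (E3). If $F$ contains a marked point, then $b$ crosses only the two walls next to it, and so it stays on a peripheral line. Otherwise, $\pi^{-1}(F)$ lifts homeomorphically to the universal cover, and $b$ stays in a ball of radius $C\log h$ in the tree.

(b) The reduced word splits into at most $R$ pieces, each of which is peripheral or has at most two letters. Realize each piece by travelling along the equator, skirting closely around the marked classes on the way. Its projection to $X$ is covered by a chain of boundedly many patches of level $0$. Now lift and use (E2).
\end{proof}

\subsection{Unlinked words}

Two reduced words are {\em linked} if they have lifts to the planar tree which cross. Up to inversion, this means that they contain subwords $xuy$ and $x'uy'$ such that $x'$ and $y'$ lie on opposite sides of $xuy$. The word $u$ may be empty. A word is {\em unlinked} if it is reduced and not linked with itself.

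\begin{lemma}\label{unlinked}
Let $w$ be an unlinked word in a surface with $N$ walls.

{\em (a)} There is a simple arc with word $w$.

{\em (b)} A maximal peripheral subword which is not at an end of $w$ has at most $2d$ letters.

{\em (c)} For $R\ge1$, the points where the arc crosses the equator split into at most $CNR$ intervals, each of which is {\em rigid for time $R$}: its strands stay consecutive and cross the same walls for $R$ steps in both directions.
\end{lemma}

\begin{proof}
(a) We first extend $w$ by one letter. Let $u$ be the longest suffix of $w$ which has an occurrence in $w^{\pm1}$ followed by a letter, and let $xu$ be the next longer suffix. The pairs $(x',y')$ such that $x'uy'$ occurs in $w^{\pm1}$ are monotone for the planar order. Among the letters following $u$, we can therefore choose $y$ so that $(x,y)$ preserves monotonicity. If $u$ is empty, take for $y$ a wall adjacent to $x$. Then $wy$ is unlinked, since shorter new subwords occurred before and longer ones have no partner. Continuing on both sides gives a bi-infinite unlinked word. In a hyperbolic metric with geodesic boundary and geodesic walls, this is the word of a simple geodesic. If the geodesic is closed, perturb it to a spiral.

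(b) Otherwise, $w$ is linked with its translate by one period of the peripheral line.

(c) The arc meets the disks in $O(N)$ families of parallel chords. So there are only $O(N)$ places where two adjacent strands stop being adjacent. Each of them affects at most $2R$ adjacent pairs (compare \cite{BS}).
\end{proof}

We will use two elementary facts. First, suppose a strand returns within $R$ steps to an interval which is rigid for time $R$. Then it returns in the same direction, because a non-empty reduced word is not its own inverse. Consequently, the word is periodic there. Second, two crossing axes share a segment shorter than the sum of their periods. So if closed words $\gamma,\gamma'$ have powers of length at least $3(|\gamma|+|\gamma'|)$ which are not linked, then the curves can be made disjoint.

Disjoint arcs may have linked reduced words, since one arc can pass around the end of the other. The next lemma limits this. Fix $\tau>1$. An edge of the reduced word of $b$ is {\em deep} if the part of $b$ before its first crossing and the part after its last crossing both have $T\ge\tau$. The deep edges form a segment. A vertex of the reduced word is {\em heavy} if, for some side edge at this vertex, the edges beyond it which $b$ crosses have size $\ge\tau$. A fan meets at most two such branches, so there are at most $2T(b)/\tau$ heavy vertices. Cut the deep segment at the heavy vertices, and delete the maximal peripheral subwords at both ends of each piece. We call what is left the {\em clean segments} of $b$.

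\begin{lemma}\label{clean}
The clean segments of a simple arc are unlinked, and their lengths are comparable to their sizes. Clean segments of two disjoint arcs are not linked.
\end{lemma}

\begin{proof}
Take disjoint lifts $a,a'$ to the universal cover, and suppose that their clean segments cross along $xuy$ and $x'uy'$. Beyond $x'$, the edges crossed by $a'$ have size $\ge\tau$, while those crossed by $a$ have size $<\tau$. So $a'$ meets a wall beyond $x'$ which $a$ does not meet. The same holds beyond $y'$, and beyond $x$ and $y$ with the roles exchanged. Attaching these four walls to the arcs gives two disjoint connected sets whose ends alternate at infinity, which is impossible. The comparison of length and size follows from Lemma \ref{unlinked}(b).
\end{proof}

Note that a deep letter of a lift can only be the survivor of a deep letter.

\subsection{Refining a spiral}

The following lemma says that a long spiral persists when marked points are added, provided that the word does not become much longer.

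\begin{lemma}\label{refine}
Let $Z\subset Z^+$, and suppose that $\Sigma_{Z^+}$ has at most $\rho$ walls, with $\rho$ large. Let $u$ be an unlinked word relative to $Z^+$ which reduces to $\gamma^K$ relative to $Z$, where $\gamma$ is a simple closed curve of length $\ell$ and $K\ge\rho^6$. If $u$ has length at most $\rho K\ell$, then it contains $\delta^k$, where $k=\lfloor K/\rho^4\rfloor$, $|\delta|_{Z^+}\le4\rho\ell$, and $\delta$ is a simple closed curve homotopic to $\gamma$ in $\Sigma_Z$.
\end{lemma}

\begin{proof}
Let $y_1<\dots<y_{K\ell}$ be the positions of the survivors, and put $R=4\rho k\ell$. By the rising sun lemma, at least half of the indices $i$ satisfy $y_j-y_i\le4\rho(j-i)$ for all $j>i$ and have $y_i$ at distance more than $R$ from the ends of $u$. For such $i$, the $R$ letters after $y_i$ sweep out a subtree, relative to $Z$, which contains $k$ turns of $\gamma$ starting with the phase $i\bmod\ell$. Paths with different phases diverge within $\ell$ steps. So a given word of length $R$ allows at most $8\rho$ phases.

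There are at most $C\rho R$ intervals in Lemma \ref{unlinked}(c), and $C\rho^2R<K\ell/2$. Hence two of our indices $i<j$ have the same interval, direction and phase. The loop from $y_i$ to $y_j$ has winding number $(j-i)/\ell$ around two marked points separated by $\gamma$. A first return to the interval closes up to a simple curve, whose winding number is at most $1$. There are therefore at least $(j-i)/\ell$ returns between $y_i$ and $y_j$, and one of them takes at most $4\rho\ell$ steps. Thus the $R$ letters after $y_i$ have a period $\delta$ of length at most $4\rho\ell$. Since their reduction runs through $\gamma^k$ and $\delta$ is simple, $\delta$ is homotopic to $\gamma$.
\end{proof}

\section{Lifts of words without spirals}\label{sec:thick}

A letter of a word is {\em $K$-free} if it is not contained in a subword of the form $\gamma^K$. We now show that few free letters survive lifting, however large the degree of the covering is.

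\begin{theorem}\label{thick}
Consider the lifts of depth $m$ from $\Sigma_Z$ to $\Sigma_{Z'}$, where both surfaces have at most $N$ walls. Let $\Lambda\ge\max(N,d^m,K)$ be a large power of $2$. If $w$ is an unlinked word of length $L\ge\exp(\log^{12}\Lambda)$, then the $K$-free letters of $w$ have at most $NL\log^4\Lambda$ survivors in all the lifts together.
\end{theorem}

Realize $w$ by a simple arc, and identify its letters with its $L$ crossing points. The letters of the lifts are the preimages of these points. Let $\chi$ be the indicator function of the survivors of free letters, and let $A=\sum\chi$. Put $\eta=\log^{-2}\Lambda$ and suppose that $A>\eta^{-2}NL$. We will find a set of sheets of the covering which is almost invariant under the monodromy of two U-turns, and then show that this is impossible.

\subsection{Two averagings}

A function with values in $[0,1]$ and sum $A$ has relative entropy at most $\log\Lambda$. By Pinsker's inequality, its averages $\chi_j$ over nested partitions satisfy
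\[
\sum_j|\chi_{j+1}-\chi_j|_{\ell^1}^2\le2A^2\log\Lambda .
\]
So among $J=\lceil2\eta^{-2}\log\Lambda\rceil$ consecutive differences, one has norm at most $\eta A$. We use this twice.

First, let $\chi_R$ be the average of $\chi$ over blocks of $R$ consecutive letters of each lift. With $Q=\Lambda^{50(J+3)}$, choose $R\in\{Q,\dots,Q^J\}$ so that $F=\chi_{QR}$ is within $\eta A$ of $\chi_R$. We call a set {\em negligible} if its $F$-mass is $O(\eta A)$. The set $\{\chi_R=0\}$ is negligible, as is the preimage of any set of $O(L/\Lambda^2)$ letters.

Second, number the crossing points along the equator. For a power of two $s$, a {\em window} of size $s$ is a dyadic interval of $s$ crossing points. For the sizes used below, the windows which are incomplete or do not lie on one wall are negligible, and we discard them. A {\em sheet} is a lift of a window. Average $F$ over the sheets of the windows of sizes $2^{\lfloor\log_2L\rfloor}/(R\Lambda^{50j})$, $1\le j\le J+1$. For two consecutive sizes $s_+$ and $\Lambda^{-50}s_+$, the averages differ by at most $\eta A$. Let $\psi$ be the average for the size $s_+$.

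From now on, we consider the sizes $s\in[\Lambda^{-20}s_+,s_+]$. Suppose that each window of size $s$ is cut into $O(N)$ intervals. The windows of size $\Lambda^{-50}s_+$ containing a cut are negligible. Hence
\begin{equation}\label{eq:transfer}
\sum_{E}\Bigl|\sum_E(F-\psi)\Bigr|=O(\eta A),
\end{equation}
where $E$ runs over the lifts of the intervals.

\subsection{Return loops}

A {\em loop} is a piece of the arc between consecutive visits to a window. The loops of one window are disjoint, so they form $O(N)$ {\em bands} of parallel loops. A loop $a$ permutes the sheets over its window.

By Lemma \ref{unlinked}(c), all windows outside a negligible set are rigid for time $L/(\Lambda^4s_+)\ge\Lambda^{46}R$. If a point of such a window returns to it within $\Lambda^{40}R$ steps, its whole block of length $R$ lies in a power $\gamma^K$, so that $\chi_R=0$ above it. Therefore, outside a negligible set, loops have length at least $\Lambda^{40}R$.

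Next, the lengths of the loops of one window add up to at most $L$. So, outside a negligible set, a point returns to its window of size $s_+$ within $t=\Lambda^2L/s_+$ steps. Also outside a negligible set, the $K\Lambda^{-20}s_+$ points on either side of it form an interval which is rigid for time $2t$. Suppose the return displaces the point by less than $\Lambda^{-20}s_+$. Then it translates this interval, and the same loop is repeated $K$ times. Again $\chi_R=0$ above the point. Thus, outside a negligible set, the first return to the window of size $s_+$ is not a return to the window of size $\Lambda^{-20}s_+$.

It follows that for some size $s$, which we now fix, the points whose first return lands in the other half of their window have $F$-mass at least $cA/\log\Lambda$. By \eqref{eq:transfer}, the same holds for their $\psi$-mass.

Call a loop a {\em U-turn} if it leaves and returns on the same side of its window $I$, and let $u(I)$ be the number of U-turns. The other loops match points on one side of $I$ with points on the other side, preserving their order. So they displace points by at most $2u(I)+2$, and only $O(u(I)+1)$ loops join the two halves of $I$. Writing $y$ for the sheets over $I$, we obtain
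\begin{equation}\label{eq:uturns}
\sum_Iu(I)\sum_y\psi(y)\ge cA/\log\Lambda .
\end{equation}

The function $F$ takes the same value at the two ends of a lifted loop, unless the loop passes from one block of length $QR$ to another. There are $O(L^2/(sQR))=O(L/\Lambda^2)$ exceptional loops. Applying \eqref{eq:transfer} to both ends of the bands gives
\begin{equation}\label{eq:invariance}
\sum_I\ \sum_{\text{loops }a}\ \sum_y|\psi(y)-\psi(ay)|=O(\eta A).
\end{equation}

Put $R'=\Lambda^2R$. A position $x$ in a lift is {\em steady} if there are survivors within $R$ of each of $x-R'$, $x$, $x+R'$, and at least $100R$ survivors in each of the two intervals between them. The other positions are negligible, since $\{F\le\eta/\Lambda\}$ is negligible and $\chi_R$ is within $\eta A$ of $F$. Call the lift of a loop $a$ from a sheet $y$ {\em good} if the window is rigid for time $R'$, the loop has length at least $3R'$, and some loop of the same band lifts from $y$ to a path with steady ends. By \eqref{eq:transfer},
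\begin{equation}\label{eq:bad}
\sum_I\ \sum_{(a,y)\text{ not good}}\psi(y)=O(\eta A).
\end{equation}

A good lift has reduced length at least $100R$. Moreover, when two good lifts are joined on opposite sides of a sheet, at most $20R$ letters of each cancel. Indeed, all strands of the sheet have the same $R'$ letters on either side. By steadiness, the geodesic of each lift passes within $3R$ of the far end of the letters on its side, and the geodesic between the two far ends passes within $3R$ of the sheet. Hence {\em a closed path of good lifts which passes through every sheet from one side to the other is not null-homotopic in $\Sigma_{Z'}$. Neither is a single good lift which closes up.}

\subsection{The Euler characteristic}

The numbers of U-turns on the two sides of a window differ by at most one, so we can match them in pairs. Compare \eqref{eq:uturns} with \eqref{eq:invariance}, \eqref{eq:bad} and $NL\le\eta^2A$. We find a window, U-turns $a,b$ on its two sides, and a level set $G=\{\psi>\theta\}$ of sheets such that
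\[
|G\triangle aG|+|G\triangle bG|+\#\{y\in G:(a,y)\text{ or }(b,y)\text{ is not good}\}+N=o(|G|)
\]
as $\Lambda\to\infty$.

Contract the window to a point. The loops $a$ and $b$ form a planar graph with three faces: one inside $a$, one inside $b$, and an outer face, whose boundary passes through the window from side to side. Consider the planar graph with vertex set $G$ whose edges are the good lifts of $a$ and $b$ with both ends in $G$. It has $(2-o(1))|G|$ edges. If it has $q$ components, then by Euler's formula these have
\begin{equation}\label{eq:euler}
2q+(1-o(1))|G|
\end{equation}
faces in total, where each component is considered on its own. All but $o(|G|)$ of these faces are bounded by complete lifts of the three original boundary curves.

A simple closed curve lifts under $g$ with degree $1$ or $d$. So the faces over $a$ or $b$ whose boundaries have degree greater than $1$ number at most $2|G|/d$. The remaining complete faces lie over the outer face or have degree $1$. By the previous subsection, each of them contains a marked class. A component with $k\ge3$ faces containing marked classes is a branch point of order $k$ in the tree which records how the components separate these classes. Hence there are at most $2q+N$ such faces. Comparison with \eqref{eq:euler} gives $(1-2/d)|G|=o(|G|)$, which is false for $d\ge3$. This proves Theorem \ref{thick}. \qed

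\section{Lifts of closed curves}\label{sec:curves}

In this section, we deal with the curves around which an arc may spiral.

\begin{theorem}\label{curves}
Let $\eps>0$, let $A$ be a sufficiently large constant, and let $n$ be large. Put $m=\lceil A\log n\rceil$, $t=2m$ and $Y_j=f^{-t}(P_{N+jt})$, where $n^2/2\le N\le n^2$. Let $\gamma\subset\Sigma_{Y_3}$ be a simple closed curve with $|\gamma|_{Y_3}\le\exp(n^{3/2})$. Suppose that any two of its lifts of depth at most $t$ can be made disjoint in $\Sigma_{Y_2}$. Then
\[
\sum_{\gamma'\subset g^{-m}(\gamma)}|\gamma'|_{P_{N-m}}\le e^{\eps m}|\gamma|_{P_N}.
\]
\end{theorem}

If $\gamma$ does not separate $P_{m+1}$, then its lifts of depth $m$ have degree $1$ and bound disjoint disks. At most $2N$ of these contain marked points, and we are done. So we assume that $\gamma$ separates $P_{m+1}$. Then each side of a lift of depth $i\le t$ contains a point of $f^{-i}(P_{m+1})$.

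We first replace $g$ by a map $\tg=g\circ\varphi$, with $\varphi$ isotopic to the identity relative to $Y_1$, such that the {\em generations} $\Gamma_i=\tg^{-i}(\gamma)$, $0\le i\le t$, are actually disjoint. Suppose $\Gamma_0,\dots,\Gamma_{i-1}$ are disjoint. Then so are $\Gamma_1,\dots,\Gamma_i$. Remove the intersections of $\Gamma_i$ with $\Gamma_0$ by pushing $\Gamma_i$ across bigons, and modify $\tg$ accordingly. A bigon contains no marked points and hence none of the other curves. Lifting an isotopy costs one index of the postcritical set, which accounts for the change from $Y_2$ to $Y_1$.

The curves of generations $1,\dots,t$ have a dual tree on which the deck group acts. Its fixed set is the {\em axis} joining the two critical points. A curve is {\em dividing} if it separates the two critical values. A dividing curve has a single lift, of degree $d$. Any other curve has $d$ lifts of degree $1$.

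\subsection{There are no Levy regions}

Let $G$ be a domain bounded by at least one of our curves. Suppose that $\tg$ maps a component $G'\subset G$ of $\tg^{-1}(G)$ homeomorphically onto $G$. Each complementary disk $U$ of $G$ lies in a complementary disk $U'$ of $G'$. Let $\phi(U)$ be the complementary disk of $G$ bounded by $\tg(\partial U')$.

\begin{lemma}\label{levy}
The map $\phi$ has a fixed point.
\end{lemma}

\begin{proof}
Otherwise $\phi$ has a cycle of length at least $2$. Let $U$ be a disk in this cycle, and let $h:G\to G'$ be the inverse of $\tg$. Every curve $h^i(\partial U)$ separates two disks of the cycle. So it has a point of $\bigcup_{e\le t}f^{-e}(P_{m+1})$ on each side.

For $i\le N/2$, these curves are isotopic, relative to those points, to successive lifts $\delta_i$ of degree $1$ under $g$ of a curve of length at most $d^t\exp(n^{3/2})$. By Lemma \ref{dictionary}(b), $\pi(\delta_i)$ lies in a patch of level at least $i-Cn^{3/2}$. A patch is a disk, so it contains one side of the curve, and thus one of the points above. Pushing forward, we see that any $t+1$ consecutive indices near $N/4$ include one for which $\pi(\delta_i)$ shares a patch of level at least $n$ with a point of $P_{m+1}$. Take two such indices which differ by a number between $m+1$ and $10m$. Pushing the later one forward, we find two distinct points of $P_{12m}$ in a patch of level at least $n/2$. This contradicts (E3).
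\end{proof}

We will find such domains as follows. Start in the component of $S\setminus(\Gamma_1\cup\dots\cup\Gamma_t)$ containing the first critical point. Cross a boundary curve $\delta$ whenever $\tg(\delta)$ lies on its other side. This process ends in a {\em sink} $G'$, a component such that $\tg(\delta)$ lies on the side of $G'$ for each of its boundary curves $\delta$. The image $\tg(G')$ is a component of $S\setminus(\Gamma_0\cup\dots\cup\Gamma_{t-1})$. Its boundary contains all these curves $\tg(\delta)$, so it does not lie beyond any $\delta$. Therefore
\begin{equation}\label{eq:sink}
G'\text{ and }\tg(G')\text{ lie in one component of }S\setminus(\Gamma_1\cup\dots\cup\Gamma_{t-1}).
\end{equation}

\subsection{Few curves are nested}

\begin{lemma}\label{nested}
Fix $\lambda\in(1,2)$. For large $n$, no two points are separated by $\lambda^{2m}$ curves of $\Gamma_m$.
\end{lemma}

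\begin{proof}
Give the curves of $\Gamma_i$ the weight $\lambda^{-i}$ for $i\le m$, and $\lambda^{-m}4^{m-i}$ for $i>m$. Let $\rho(x,y)$ be the total weight of the curves separating $x$ from $y$. If the lemma fails, this tree metric has diameter at least $\lambda^m$. A geodesic is folded at most once by $\tg$, so at most $2^i$ curves of $\Gamma_i$ separate two points. Thus $\Gamma_0$ and $\Gamma_t$ each contribute at most $1$ to $\rho$. Call a pair $x,y$ {\em unfolded} if it is not separated by two curves with the same image. For such a pair,
\begin{equation}\label{eq:unfolded}
\rho(\tg x,\tg y)\ge\lambda(\rho(x,y)-1).
\end{equation}

Take $x$ in the sink, so that $\rho(x,\tg x)\le2$. Let $R$ be the weight of the curves which separate $x$ from both critical points, and let $y$ be a point farthest from $x$. Some deck translate $x'$ of $x$ forms an unfolded pair with $y$, and $\rho(x,x')\le2R+2$. By \eqref{eq:unfolded},
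\[
\rho(x,y)+2\ge\lambda(\rho(x,y)-2R-3).
\]
Hence $R\ge c\lambda^m$ is large.

Remove all curves of generation $<t$ at distance at least $R/2$ from $x$, and let $G$ be the component containing $x$. The curves separating $x$ from both critical values have weight at least $R-3$. So both critical values lie in one complementary disk of $G$. The component $G'\ni x$ of $\tg^{-1}(G)$ therefore misses the axis and maps homeomorphically onto $G$. By \eqref{eq:unfolded}, it lies within distance $R/(2\lambda)+5$ of $x$, so $G'\subset G$.

Let $U$ be fixed by $\phi$. If $U'$ contains the critical points, then $\partial U'$ was crossed on the way to the sink. Its image then lies on the side of $x$ and cannot be $\partial U$. Otherwise, $\tg$ maps $U'$ homeomorphically onto $U\subset U'$. This contradicts \eqref{eq:unfolded} for $x$ and the farthest point of $U'$. Thus $\phi$ has no fixed point, contrary to Lemma \ref{levy}.
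\end{proof}

\subsection{No curve becomes long}

\begin{lemma}\label{long}
Let $\gamma_0=\gamma,\gamma_1,\dots,\gamma_m$ be successive lifts. For any fixed $p_0$ and large $n$,
\[
|\gamma_m|_{P_{N-m}}\le N^{Cp_0}d^{2m/p_0}|\gamma|_{P_N}.
\]
\end{lemma}

\begin{proof}
We measure $\gamma_i$ relative to $P_{N-i}$. The length can increase only after a dividing curve, and then at most by the factor $d$. Let $\gamma_a$ be the first dividing curve, and work with $\tg$.

Apply the sink construction to the family formed by $\gamma_a$ and its lifts of depth at most $t-a$. Suppose the sink $G'$ maps homeomorphically onto $G=\tg(G')$. Then the dividing curve $\gamma_a$ is not in $\partial G$, so $G'\subset G$ by \eqref{eq:sink}. By the definition of a sink, $\phi$ has no fixed point, which is impossible. Hence $G'=\tg^{-1}(G)$. A point $x\in G$ is thus joined to all its preimages by paths which avoid the lifts of $\gamma_a$ of depths $1,\dots,t-a-1$. Lifting these paths shows that for $i<t-a$, the set $\tg^{-i}(x)$ is not separated by $\tg^{-i}(\gamma_a)$. So the side of $\gamma_a$ containing $x$ has connected preimages, and the other side $D_a$ pulls back to disks. We obtain disks $D_i$ with $\partial D_i=\gamma_i$ and $\tg(D_{i+1})=D_i$, each containing at most one critical value.

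Let $x_i$ be the set of critical values in $D_i$. Let $b$ be the last index such that $x_b=x_{b+p}\ne\emptyset$ for some $1\le p\le p_0$ with $b+p\le m$. If there is none, put $b=a$. After $b$, there are at most $2m/p_0+2$ dividing curves. So it remains to bound $|\gamma_b|$.

The disks $D_b$ and $D_{b+p}$ are nested. Pushing forward, $D_i$ and $D_{i+p}$ are nested in the same order for all $a\le i\le b$. Hence $x_i$ is monotone along each residue class modulo $p$, and $x_i\ne x_{i+p}$ for at most $p$ indices $i\le b$. For all other $i$, the annulus $A_i$ between $\gamma_i$ and $\gamma_{i+p}$ is covered by $A_{i+1}$. It suffices to show that the length grows by at most a factor $N^C$ over a stretch $[i,i+kp]$ without exceptional indices.

Return to $g$, and realize $\gamma_i$ and $\gamma_{i+p}$ by disjoint curves with reduced words relative to $P_{N-i-p}$. In the annulus between them, any point can be joined to either boundary with at most $\ell=C(d^p|\gamma_i|+N)$ crossings of the equator. The same bound holds for the tracks of the homotopy which reduces the lift of $\gamma_i$ to $\gamma_{i+p}$. Concatenating lifts of the annulus and of this homotopy gives a homotopy from $\gamma_i$ to $\gamma_{i+kp}$. It sweeps over marked classes at most $2Nk$ times. Lifting preserves the number of crossings, so each of these classes is joined to $\gamma_i$ within the homotopy by a path with at most $2k\ell$ crossings. Stopping each path when it meets an earlier one gives a forest. The curve $\gamma_{i+kp}$ is homotopic to the curve which follows $\gamma_i$ and runs around this forest. Its length is at most $N^C|\gamma_i|$.
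\end{proof}

The curves of $\Gamma_m$ fall into at most $4N$ non-trivial isotopy classes relative to $P_{N-m}$. By Lemma \ref{nested}, each class contains at most $\lambda^{2m}$ of them. Choose $\lambda$ close to $1$, then $p_0$ large, and then $A$ large. Together with Lemma \ref{long}, this proves Theorem \ref{curves}. \qed

\section{Lifts of wandering arcs}\label{sec:arcs}

We now combine the two previous sections.

\begin{theorem}\label{arcs}
Fix $\eps>0$ and $C_0>1$, and let $n$ be large. Let $b\subset\Sigma_{P_{n^2}}$ be a simple arc with $1\le T(b)\le C_0^n$ and $g^p(b)\cap b=\emptyset$ for $1\le p\le n$. Then for any $j\le n$, at most $e^{\eps n}T(b)$ lifts $b'$ of depth $j$ satisfy $\|b'\|\ge e^{\eps n}$ relative to $P_{n^2-2j}$.
\end{theorem}

Throughout the proof, the index of the marked set drops by $2$ with every lift. Lifts of $b$ whose depths differ by at most $n$ are disjoint. We may assume that $1/\eps$ is a large integer, and it suffices to prove the bound with $e^{C\eps n}T(b)$. Take $m$ and $t=2m$ from Theorem \ref{curves}, with $e^{\eps m}\ge n^3$, and put
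\[
M=m/\eps,\qquad\rho=d^{M/\eps},\qquad K=\rho^{80},\qquad\Phi(b)=\|b\|^{1-\eps}\,T(b)^\eps .
\]
The numbers $\rho$ and $K$ are polynomial in $n$.

\begin{lemma}\label{block}
Let $a$ be a subarc of a lift of $b$, with $\|a\|\ge\exp(\log^{14}n)$. Each lift of $a$ of depth $M$ can be cut into three arcs, so that the sum of $\Phi$ over all the resulting arcs is at most $e^{C\eps M}\Phi(a)$.
\end{lemma}

\begin{proof}
Define deep edges using $\tau=T(a)/\rho$. Every lift of $a$ then has $O(\rho)$ clean segments. Let $X_i$ be the total size of the deep segments of the lifts of depth $i$. We claim that
\begin{equation}\label{eq:recursion}
X_{i+m}\le e^{2\eps m}X_i+\|a\|,\qquad 3t\le i\le M-m.
\end{equation}
As $X_{3t}\le d^{6m}\|a\|$, the claim gives $X_M\le e^{C\eps M}\|a\|$. Cut each lift of depth $M$ into two end arcs with $T\le\tau+1$ and a middle arc whose reduced word is the deep segment. The end arcs contribute at most $4d^M\rho^{-\eps}\Phi(a)=4\Phi(a)$. By H\"older's inequality, the middle arcs contribute at most $d^{\eps M}X_M^{1-\eps}T(a)^\eps$. So the lemma follows from \eqref{eq:recursion}.

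Let $P_N$ be the marked set at depth $i$. The deep letters of depth $i+m$ are survivors of deep letters of depth $i$, and we may begin the reduction inside each clean segment. The deleted peripheral subwords and the clean segments shorter than $\exp(\log^{13}n)$ contribute at most $\|a\|/2$ to $X_{i+m}$. By Theorem \ref{thick}, the $K$-free letters of the other clean segments contribute at most $n^3X_i$. Cover the remaining letters, with multiplicity at most $2$, by {\em spirals} $\gamma^k$, where $k\ge K$ and $\gamma$ is a simple closed curve.

Consider the auxiliary marked sets $B_l=f^{-(2t-l)}(P_{N+4t})$, $0\le l\le t$. They contain $Y_3\supset P_N$. Since $i\ge3t$, the map $f^i$ sends them into the marked set $P_{N+2i}$ of $a$. So a lift of depth $i$ has $\|\cdot\|\le\|a\|$ and $T\le T(a)$ relative to each $B_l$. Reduce its word from $B_l$ to $Y_3$, and then to $P_N$. Divide a spiral into blocks of $\rho^{70}$ turns. Each block comes from a deep subword relative to $B_l$. Call the block {\em stretched} if for some $l$, the size of this subword exceeds $\rho$ times the length of the block. The stretched blocks have total length at most $Ctd^i\|a\|/\rho$. Therefore, the spirals in which at least half of the blocks are stretched contribute at most $\|a\|/2$ to $X_{i+m}$.

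Any other spiral has at least $\rho^{10}/2$ blocks which are not stretched. For one of them, the subwords lie in clean segments for all $l$. Write $\ell=|\gamma|_{P_N}$. The subword relative to $Y_3$ can be required to lie in a clean segment as well. Lemma \ref{refine}, with parameter $\rho^2$, finds in it $\rho^{62}$ turns of a curve $\gamma^+$ homotopic to $\gamma$. A second application, with parameter $\rho^{10}$, finds $\rho^{22}$ turns of a curve $\delta_l$ relative to $B_l$, which is homotopic to $\gamma^+$ and has length between $\ell$ and $16\rho^{12}\ell$.

Lift the latter by $g^l$. For every $l$, this gives subwords of clean segments relative to the same marked set $f^{-l}(B_l)=B_0$. They have length at least $\rho^{22}\ell$ and period at most $\rho^{14}\ell$, and they belong to disjoint arcs. By Lemma \ref{clean}, the corresponding closed curves can be made pairwise disjoint. Relative to $Y_2$, these curves are all the lifts of $\gamma^+$ of depth at most $t$. So Theorem \ref{curves} applies to $\gamma^+$.

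A component $\gamma'$ of $g^{-m}(\gamma)$ of degree $D$ carries $D$ lifts of $\gamma^k$. Each subword of such a lift has reduced length at most $(k/D)|\gamma'|+3D\ell$. Hence the spiral has at most $e^{\eps m}k\ell+3d^{2m}\ell\le2e^{\eps m}k\ell$ survivors. Summing over the spirals proves \eqref{eq:recursion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arcs}]
Apply the lemma $\lfloor j/M\rfloor$ times, discarding the arcs with $\|a\|<\exp(\log^{14}n)$ as they appear. The sum of $\Phi$ over the remaining arcs, and hence their number, is at most $e^{C\eps n}T(b)$. A lift of $b$ is cut into at most $3^{n/M}=e^{o(n)}$ pieces. If they have all been discarded, its reduced word has size $e^{o(n)}$. The last steps, fewer than $M$ in number, cost a factor $d^M$.
\end{proof}

\section{The moduli are bounded}\label{sec:modulus}

Let $M_k$ be the modulus in $S_k$ of the family of curves $c$ with $\diam\pi(c)\ge r$, and let $M_k^*=\max_{l\le k}M_l$. These numbers are finite, since $\pi$ is uniformly continuous.

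\begin{theorem}\label{bounded}
The sequence $M_k$ is bounded.
\end{theorem}

\subsection{Two moduli estimates}

Pulling back an admissible metric by $g^h:S_k\to S_{k-h}$ gives:
\begin{enumerate}[leftmargin=1.5cm,label={\rm (M\arabic*)}]
\item For $k\ge h$, the curves with $\diam f^h(\pi(c))\ge r$ have modulus at most $d^hM_k^*$ in $S_k$. In particular, by (E1), the curves with $\diam\pi(c)\ge\delta$ have modulus at most $C(\delta)M_k^*$.
\item Given $\delta,\eps>0$, there is a $\delta'>0$ such that for all $x\in X$ and all large $k$, the curves for which $\pi(c)$ has diameter $\ge\delta$ and meets $B(x,\delta')$ have modulus at most $\eps M_k^*$.
\end{enumerate}
For (M2), use (E4) to choose small patches $V_1\supset\dots\supset V_{J+1}\ni x$, each much smaller than the previous one. If $V_j$ has level $n$, then a curve crossing $V_j\setminus V_{j+1}$ has $f^n$-image of diameter at least $r$. Pulling back gives admissible metrics on these $J$ disjoint sets, each of area at most $2DM_k^*$. Their average has area at most $2DM_k^*/J$. Uniformity in $x$ follows from compactness.

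\subsection{A limiting family of arcs}

Suppose that the $M_k$ are unbounded. We let $k$ run through a sequence along which $M_k=M_k^*\to\infty$, and pass to subsequences freely.

Cover $X$ by finitely many small closed disks. For two disjoint ones, the curves joining their preimages have modulus at least $cM_k$. Let $\mathbb A\subset X$ be the annulus between them. In $S_k$, its preimage is conformally a cylinder $\TT\times(0,m_k)$ with $m_k\le C/M_k$. Write $\theta_k$ for the angular coordinate and $\ell_\theta$ for the vertical segments. The segments with $\theta\in E$ have modulus $|E|/m_k\ge c|E|M_k$. Therefore, if $\theta$ is chosen uniformly and a family of curves has modulus at most $AM_k$, then
\begin{equation}\label{eq:probability}
\mathbb P(\ell_\theta\text{ contains }L\text{ disjoint curves of the family})\le CA/L^2.
\end{equation}

By (M1), for each $\delta$, the number of disjoint subpaths of $\pi(\ell_\theta)$ of diameter $\ge\delta$ is bounded in probability. So the laws of the paths $\pi(\ell_\theta)$, up to parametrization, are tight \cite{AB}. Let $\nu$ be a limiting law of the pairs $(\theta,\pi(\ell_\theta))$. By (M2), the segments meeting the preimage of a small ball form a short arc of parameters. Hence $\theta_k\to u\circ\pi$ locally uniformly, for a continuous map $u:\mathbb A\to\TT$. For $\nu$-almost every $(\theta,a)$, the part of $a$ in $\mathbb A$ lies in $\{u=\theta\}$. Also by (M2), almost every path avoids the countable set formed by the preperiodic points and the grand orbits of the critical points.

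Let $\tau$ be a homeomorphic branch of $f^{-i}\circ f^j$ between two disks in $\mathbb A$. The corresponding branch $\tilde\tau$ of $g^{-i}\circ g^j$ is quasiconformal in $S_k$, with dilatation independent of $k$. The expected variation of $\theta_k\circ\tilde\tau$ along $\ell_\theta$ is thus at most
\[
\int|\nabla\theta_k|\,|\nabla(\theta_k\circ\tilde\tau)|\le C(i,j)\,m_k\to0.
\]
So almost surely, all the functions $u\circ\tau$ are locally constant along $a$. Consequently, $u$ takes only countably many values on the grand orbit of $a\cap\mathbb A$. We keep only the paths with all these properties.

Call a set {\em admissible} if it is a finite union of sets $f^{-i}(f^j(a'))$, where the $a'\subset\mathbb A$ are compact subpaths of the paths that we kept. By Moore's triod theorem \cite{Moore}, a maximal disjoint collection of triods contained in admissible sets is countable. The grand orbits of these triods meet our paths for only countably many $\theta$. Discard those paths. Now no admissible set contains a triod. Being locally connected, an admissible set is a finite disjoint union of arcs and Jordan curves. Thus the union of all admissible sets is partitioned into {\em strings}, each of which is a Jordan curve or an increasing union of arcs. The map $f$ takes strings into strings and is locally injective on them.

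\begin{lemma}\label{wandering}
Each remaining path contains an arc whose forward images are pairwise disjoint.
\end{lemma}

\begin{proof}
Take an arc of the path in $\mathbb A$. If its images lie on distinct strings, we are done. Otherwise, one of them lies on a string of some period $p$. Suppose this string is a Jordan curve. Then $f^p$ covers it, and by (E1), each of its subarcs is eventually mapped onto the whole curve. So every subarc contains a preperiodic point, which is excluded. Hence the string is an interval, on which $f^p$ is injective. For an injective map of an interval, a non-periodic point has a neighbourhood with disjoint images.
\end{proof}

Near an interior point of this arc, the path coincides with the arc. So we can find closed disks $D_1\subset\operatorname{int}D_2$ in $\mathbb A$ and a compact set $\mathcal K$ of remaining paths with $\nu(\mathcal K)>0$, such that every $a\in\mathcal K$ enters the interior of $D_1$ and leaves $D_2$, and the forward images of $a\cap D_2$ are pairwise disjoint. With probability bounded below, $\pi(\ell_\theta)$ lies within $o(1)$ of $\mathcal K$. For these $\theta$, choose a subarc $j_\theta\subset\ell_\theta$ which projects to a crossing of $D_2\setminus D_1$. These crossings have diameter at least some $r_1>0$.

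\subsection{An arc with too many lifts}

Fix a large $n$ and put $h=\lceil\log^3n\rceil$. Let $L(\theta)$ be the largest number of disjoint subarcs of $j_\theta$ whose images under $f^{n+h}\circ\pi$ have diameter $\ge r$. The projection of $j_\theta$ is covered by a chain of $L(\theta)+1$ patches of level $n+h$, so $L(\theta)\ge e^{cn}$ by (E2). By \eqref{eq:probability} and (M1), $L(\theta)\le d^n$ outside a set of probability $o(1)$. Hence there are a number $L\in[e^{cn},d^n]$ and a set $E$ with $|E|\ge c/n$ on which $L\le L(\theta)<2L$.

Let $Q$ be the maximal multiplicity of $g^n$ on $\bigcup_{\theta\in E}j_\theta$. Pull back the metric of (M1) from $S_{k-n}$ and restrict it to this union. The result has area at most $2Qd^hM_k$, and it gives each $j_\theta$ length at least $L$. Therefore $c|E|M_k\le Qd^hM_k/L^2$, that is,
\begin{equation}\label{eq:many}
Q\ge e^{-o(n)}L^2.
\end{equation}

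Choose $Q$ points of the union with the same image under $g^n$, and let $k\to\infty$ with $Q$ and $L$ constant. We obtain arcs $W_1,\dots,W_Q\subset D_2$ on paths of $\mathcal K$, and points $x_i\in W_i$ with a common image $y=f^n(x_i)$. The $x_i$ are distinct, because $y$ is not postcritical. Each $x_i$ cuts off a part of $W_i$ of diameter at least $r_1/2$. The images of these parts run monotonically along the string of $y$, and at least half of them run in the same direction. Let $b$ be the one among these which runs farthest. Then $b$ has at least $Q/2$ lifts of depth $n$ with diameter at least $r_1/2$. It is disjoint from its forward images, and it splits into at most $CL$ pieces, each of which lies in a patch of level $h$.

If $b$ winds around a closed string, we perturb it to a simple spiral. Since $\pi$ is a limit of homeomorphisms, we can then replace $b$ by a smooth simple arc in $\Sigma_{P_{n^2}}$ with $g^p(b)\cap b=\emptyset$ for $1\le p\le n$. The other two properties persist, with $r_1/3$ in place of $r_1/2$.

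Let $b_I$ run over the dyadic unions of consecutive pieces. By Lemma \ref{dictionary}(a), $\sum_IT(b_I)\le e^{o(n)}L$. Fix a small $\eps>0$, and put $j=n-\lceil C_1\eps n\rceil$ with a large constant $C_1$. Consider a lift of $b$ of depth $j$ in which all the arcs $b_I$ have $\|\cdot\|<e^{\eps n}$. By Lemma \ref{dictionary}(b), after lifting further to depth $n$, the endpoints of each $b_I$ lie in a common patch of level at least $\eps n$. Any two division points are joined by $O(n)$ dyadic arcs. By (E1) and (E2), the projections of the resulting lifts of $b$ have diameter less than $r_1/3$. Theorem \ref{arcs} bounds the number of the other lifts, and gives
\[
Q/2\le d^{\,n-j}e^{\eps n+o(n)}L.
\]
For small $\eps$ and large $n$, this contradicts \eqref{eq:many}, since $L\ge e^{cn}$. This proves Theorem \ref{bounded}. \qed

\section{The rational map}\label{sec:convergence}

We can now finish the proof of Theorem \ref{main}. Let $\Phi_k:S_k\to\sph$ be the conformal maps which send three fixed points with distinct projections in $X$ to $0,1,\infty$.

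\begin{lemma}\label{limits}
Every subsequence of the $\Phi_k$ has a further subsequence which converges uniformly to $\varphi\circ\pi$, where $\varphi:X\to\sph$ is a homeomorphism. These homeomorphisms form a compact family.
\end{lemma}

\begin{proof}
Let $B\subset X$ be a small ball. Two of the normalization points can be joined by a continuum whose projection stays at a definite distance from $B$. By (M2) and Theorem \ref{bounded}, the curves joining this continuum to $\pi^{-1}(B)$ have small modulus. Hence $\Phi_k(\pi^{-1}(B))$ has small spherical diameter, uniformly for large $k$. This gives subsequential limits $\varphi\circ\pi$, with $\varphi$ surjective and in a closed equicontinuous family.

Suppose $\varphi(x)=\varphi(x')$ with $x\ne x'$. The round circles around this point which separate the $\Phi_k$-images of $\pi^{-1}\{x,x'\}$ from two normalization points have modulus tending to infinity. Their projections to $X$ have diameters bounded below, because the preimage of a small disk in $X$ is a disk. This contradicts (M1).
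\end{proof}

Choose a subsequence along which $\Phi_{k-j}\to\varphi_j\circ\pi$ for every $j\ge0$. The maps $\varphi_{j+n}\circ f^n\circ\varphi_j^{-1}$ are rational, and each $H_j=\varphi_j\circ\varphi_0^{-1}$ is quasiconformal. We claim that the dilatations of the $H_j$ are uniformly bounded.

Fix $x\in X$. For $n$ and $U$ as in (E4), let $V_n$ be the component of $f^{-n}(B(f^n(x),r))$ containing $x$. The rational map $\varphi_{j+n}\circ f^n\circ\varphi_j^{-1}$ has degree at most $D$ on the corresponding pullback of the disk $\varphi_{j+n}(U)$. We apply the distortion theorem for proper maps of bounded degree \cite{CJY} and the compactness in Lemma \ref{limits}. They show that the ratio of the outer and inner radii of $\varphi_j(V_n)$ about $\varphi_j(x)$ is at most a constant $E$, independent of $j$, $n$ and $x$. The sets $V_n$ shrink to $x$. So $H_j$ has dilatation at most $E^2$ wherever it has a non-singular derivative, which proves the claim.

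The map $\hat f=\varphi_0\circ f\circ\varphi_0^{-1}$ satisfies
\[
\hat f^{\,j}=H_j^{-1}\circ(\varphi_j\circ f^j\circ\varphi_0^{-1}).
\]
Its iterates are therefore uniformly quasiregular. By a theorem of Sullivan \cite{Sullivan}, such a map of the sphere is quasiconformally conjugate to a rational map. Thus the two polynomials are conformally mateable, and Theorem \ref{main} is proved. \qed

\end{document}
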